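\documentclass[leqno,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,etoolbox}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{step}{Step}
\AtBeginEnvironment{proof}{\setcounter{step}{0}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\bv}{\mathbf v}
\newcommand{\rd}{\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fF}{\mathfrak F}
\newcommand{\sD}{\mathsf D}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\del}{\partial}
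\newcommand{\delbar}{\bar\partial}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}

\title{Generic Fueter maps do not bubble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that, for a generic Hamiltonian perturbation, every sequence of Fueter maps of bounded energy from a closed $3$--manifold to a compact hyperkähler manifold has a subsequence which converges strongly in $W^{1,2}$, and smoothly outside a closed set of $\cH^1$--measure zero. The same holds in generic compact families of any dimension. Nothing is assumed about the singularities of the limit or about the rational curves in the target. The proof rests on a quantitative form of Mumford's theorem on holomorphic $2$--forms and rational curves. It allows us to linearise the Fueter equation at almost every point of the bubbling locus, whether or not the limit is continuous there.
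\end{abstract}

\section{Introduction}

Let $M$ be a closed oriented $3$--manifold and let $(X,g,I_1,I_2,I_3)$ be a compact hyperkähler manifold. A frame $\bv=(v_1,v_2,v_3)$ of $TM$ determines a metric, in which it is orthonormal. We write $\nabla_au:=\rd u(v_a)$.

\begin{definition}
A \textbf{Fueter map} for the frame $\bv$ and the Hamiltonian $H\colon M\times X\to\R$ is a solution $u\colon M\to X$ of
\begin{equation}
\fF u:=\sum_{a=1}^3I_a\nabla_au=\nabla H(\cdot,u).
\end{equation}
The gradient of $H$ is taken along $X$.
\end{definition}

For flat $X$, Hohloch, Noetzel, and Salamon \cite{HNS09,Sal13} constructed a Floer homology generated by Fueter maps. For other targets, such as $K3$ surfaces, the basic obstacle is non-compactness. Adapting the work of Lin \cite{Lin99} on harmonic maps, Walpuski \cite{Wal17} proved that a sequence $(u_i)$ of Fueter maps of bounded energy subconverges to a map $u$ outside a closed set $S=\Gamma\cup\sing(u)$ of finite length, and that
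\[
|\rd u_i|^2\,\vol\wto|\rd u|^2\,\vol+\nu .
\]
The \textbf{bubbling locus} $\Gamma$ is the support of the \textbf{defect measure} $\nu$. Along it energy is lost to holomorphic spheres. The set
\[
\sing(u):=\Big\{x\in M:\limsup_{r\downarrow0}\frac1r\int_{B_r(x)}|\rd u|^2>0\Big\}
\]
has $\cH^1$--measure zero.

\begin{example}[{\cite[Example 1.8]{Wal17}, due to Hohloch, Noetzel, and Salamon}]
Composing the Hopf fibration with a degenerating family of parametrisations of a rational curve in a $K3$ surface gives Fueter maps on $S^3$, with $H=0$, which lose all their energy along a Hopf circle.
\end{example}

Walpuski asked how much of this non-compactness survives for generic data. Our main result is that bubbling does not survive, not even in families.

\begin{theorem}\label{Thm_A}
Let $P$ be a compact manifold, possibly a point or with boundary, and let $(\bv_s)_{s\in P}$ be a smooth family of frames. There is a residual subset of $C^\infty(P\times M\times X)$ whose elements $(H_s)_{s\in P}$ have the following property. Suppose that $(\bv_i,H_i)\to(\bv_s,H_s)$ in $C^\infty$ for some $s\in P$, and that $u_i$ are Fueter maps for $(\bv_i,H_i)$ of bounded energy. Then, along a subsequence:
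\begin{itemize}
\item $u_i$ converges strongly in $W^{1,2}$ to a map $u$; that is, $\nu=0$ and $\Gamma=\varnothing$.
\item $\sing(u)$ is closed, $\cH^1(\sing(u))=0$, and $u_i\to u$ in $C^\infty_{\rm loc}(M\setminus\sing(u))$.
\item $\rd(u^*\eta)=0$ on $M$, in the sense of distributions, for every closed $2$--form $\eta$ on $X$.
\end{itemize}
\end{theorem}

\begin{remark}
The closest earlier result is due to Rzemieniecki \cite{Rze26}. He proved that bubbling has infinite codimension under two hypotheses: that $u$ extends smoothly to all of $M$, and that a bubble at $x$ passes through $u(x)$ for a set of $x\in\Gamma$ of positive measure. Theorem~\ref{Thm_A} removes both. We take from his work the idea that $u$ should map a large part of $\Gamma$ into a proper submanifold of $X$, and that this is too much to ask of a generic Hamiltonian. His proof uses Fredholm theory for smooth maps, which is not available here.
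\end{remark}

\begin{remark}
Bellettini and Tian \cite{BT19} proved that the density of $\nu$ is a sum of energies of bubbles. They singled out the closedness of $u^*\eta$ as a central question for compactifying moduli spaces, because it need not pass to weak limits. Theorem~\ref{Thm_A} settles it for generic Hamiltonians in dimension three.
\end{remark}

\begin{remark}
We do not prove that $\sing(u)$ is empty or finite. The theorem leaves this set as the only source of non-compactness at bounded energy, but it does not by itself define a count. Like \cite{HNS09,Rze26} we treat maps, not sections of general hyperkähler bundles.
\end{remark}

The difficulty is that $u$ might be discontinuous at every point of $\Gamma$. For instance, $\Gamma$ could be a Cantor set of positive length whose gaps are bridged by thin spheres belonging to $u$ itself. We show that, nevertheless, at almost every point of $\Gamma$ the difference between $u$ and a smooth approximate solution $w$ is governed by the linear Dirac equation (Section~\ref{Sec_Linear}). The relevant energy estimate contains one term which is linear, rather than quadratic, in $u-w$. It pairs the velocity of $w$ along $\Gamma$ with the residue of the spheres, and is controlled by the inequality of Section~\ref{Sec_Spheres}. The linearised solutions obey a constraint along $\Gamma$ (Sections~\ref{Sec_Values} and~\ref{Sec_Necks}). An iteration in the manner of Campanato \cite{Cam63} then approximates $u$ to high order, and a lacunary perturbation of the Hamiltonian makes the constraint impossible to satisfy (Section~\ref{Sec_Proof}).

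\paragraph{Conventions}
We write $x\lesssim y$ if $x\le cy$ for a constant $c$ independent of the indices and scales under consideration. We set $D_s:=\{z\in\C:|z|<s\}$, $Q_s:=(-s,s)\times D_s$, $Q:=Q_1$, and $S^2=\C\cup\{\infty\}$. We fix an isometric embedding of $X$ in a Euclidean space.

\section{Fueter limits}

We have to allow limiting Hamiltonians of finite regularity.

\begin{definition}
Let $\bv$ be a smooth frame and $H\in C^3(M\times X)$. A \textbf{Fueter limit} for $(\bv,H)$ is a pair $(u,\nu)$ for which there are smooth $(\bv_i,H_i)\to(\bv,H)$ in $C^\infty\times C^3$ and smooth Fueter maps $u_i$ for $(\bv_i,H_i)$ with
\[
u_i\wto u\ \text{ in }W^{1,2}\qquad\text{and}\qquad|\rd u_i|^2\,\vol\wto\mu:=|\rd u|^2\,\vol+\nu .
\]
\end{definition}

The following is contained in \cite[Theorem 1.9, Propositions 2.1 and 3.1]{Wal17}. It is stated there for fixed data. The proofs use only bounds on the frame and on two derivatives of $\nabla H$, so they apply to converging data.

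\begin{theorem}[Walpuski]\label{Thm_W}
For every Fueter limit there are $\epsilon_0>0$ and a closed set $S=\operatorname{supp}\nu\cup\sing(u)$ with the following properties.
\begin{enumerate}[(W1)]
\item $\mu(B_r(x))\lesssim r$, and $u_i\to u$ in $C^1_{\rm loc}(M\setminus S)$. The convergence is smooth if $H_i\to H$ smoothly.
\item If $r$ is small and $\epsilon:=r^{-1}\mu(B_r(x))<\epsilon_0$, then $x\notin S$ and $|\rd u|^2(x)\lesssim r^{-2}\epsilon+1$.
\item $\cH^1(\sing(u))=0$ and $\nu$ is $\cH^1$--rectifiable. At $\nu$--almost every point its tangent line is spanned by $\sum\xi_av_a$, where $\xi\in S^2$ is such that $(X,-\sum\xi_aI_a)$ contains a non-constant holomorphic sphere.
\end{enumerate}
\end{theorem}

Choose finitely many smooth functions $\ell$ on $M$ whose differentials span every cotangent space, and likewise functions $\varphi$ on $X$. Let $(\ell_j,\varphi_j)_{j\ge1}$ run through all pairs of these, each infinitely often. For integers $N\ge3$ and $k\ge2$ set
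\begin{equation}\label{Eq_Lambda}
k_j:=k^{j!},\qquad\epsilon_j:=k_j^{-N-1},\qquad\Lambda(x,y):=\sum_{j=1}^\infty\epsilon_j\sin(k_j\ell_j(x))\,\varphi_j(y).
\end{equation}
The series converges in $C^N$, and its partial sums have $C^N$--norm $O(1/k)$.

\begin{theorem}\label{Thm_B}
For every smooth frame $\bv$ and every smooth $H_0$, each Fueter limit for $(\bv,H_0+\Lambda)$ has $\nu=0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Thm_A} assuming Theorem~\ref{Thm_B}]
The existence of a Fueter limit with $\mu(M)\le E$ and $\nu(M)\ge1/E$ is a closed condition on $(\bv,H)$ in $C^\infty\times C^3$. To see this, take a diagonal sequence. The total mass $\mu(M)$ passes to the limit, and the energy of $u$ is lower semi-continuous.

Let $\mathcal B_E\subset C^\infty(P\times M\times X)$ be the set of families for which this condition holds at some $s\in P$. It is closed. If it contained a neighbourhood of a family $H$, then for suitable $N$ and $k$ it would contain the sum of $H$ and each partial sum of $\Lambda$. By compactness of $P$, some $(\bv_s,H_s+\Lambda)$ would then have a Fueter limit with $\nu\ne0$, contrary to Theorem~\ref{Thm_B}.

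So the complement of $\bigcup_{E\in\mathbf N}\mathcal B_E$ is residual, and for its elements $\nu$ always vanishes. This gives the first assertion. The second follows from Theorem~\ref{Thm_W}, and the third from the convergence $u_i^*\eta\to u^*\eta$ in $L^1$.
\end{proof}

\section{Approximately holomorphic spheres}\label{Sec_Spheres}

In this section $(X,J)$ is any compact Kähler manifold, of complex dimension $n$, and $\Omega$ is a holomorphic $2$--form. If a marked point on a rational curve moves with velocity $\xi$ as the curve varies holomorphically, then $\xi$ is $\Omega$--orthogonal to the curve. This goes back to Mumford \cite{Mum68}. We need a version for almost holomorphic maps with an almost linear error. An inequality with a Łojasiewicz exponent less than one would not suffice.

\begin{prop}\label{Prop_Mumford}
There are countably many connected, locally closed complex submanifolds $Y\subset X$, and Borel subsets $Y^\circ\subset Y$ which together cover $X$, with the following property. Let $p\in Y^\circ$ and $E>0$, and let $B$ be a ball around $p$ which is relatively compact in a holomorphic chart. Then there are $c>0$ and a neighbourhood $U$ of $p$ such that the following holds.

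Let $f\colon S^2\to X$ be Lipschitz with $\int|\rd f|^2\le E$. Suppose that $f$ maps $\{|z|\ge1\}$ holomorphically into $B$, with
\[
f(z)=q+\lambda/z+O(|z|^{-2})\qquad\text{and}\qquad q\in Y\cap U .
\]
Then for all $\xi\in T_qY$ and $\epsilon\in(0,1/2]$
\begin{equation}\label{Eq_Mumford}
|\Omega_q(\xi,\lambda)|\le c\,|\xi|\,\big(\epsilon+\|\delbar f\|_{L^2}\big)\log(1/\epsilon).
\end{equation}
\end{prop}

We use the Cauchy--Pompeiu formula in the following form. Let $A$ be an annulus in a fixed disc $D$ and $f\in C^0\cap W^{1,2}(A,\C^n)$. Then $f=f_++f_-+T$. Here $f_+$ is the Cauchy integral over the outer circle, which is holomorphic inside that circle. The Cauchy integral $f_-$ over the inner circle is holomorphic outside it and vanishes at $\infty$. For every disc $D'\subset D$ of radius $\rho\le1/2$,
\begin{equation}\label{Eq_CP}
\|T\|_{W^{1,2}(D)}+\frac{\|T\|_{L^2(D')}}{\rho\sqrt{\log(1/\rho)}}\lesssim\|\del_{\bar z}f\|_{L^2(A)} .
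\end{equation}

A \textbf{tree of spheres} consists of a finite rooted tree, a holomorphic map $f_\alpha\colon S^2\to X$ for each vertex $\alpha$, and a point $c_\alpha\in\C$ for each vertex $\alpha$ with a parent $\alpha^-$. We require that siblings have distinct $c_\alpha$ and that $f_{\alpha^-}(c_\alpha)=f_\alpha(\infty)$. Constant maps are allowed. With the uniform topology, trees of spheres form a separable metric space.

Continuous maps $g_i\colon S^2\to X$ \textbf{converge} to such a tree if there are affine coordinates $z_\alpha$, depending on $i$, with $z_{\rm root}=z$ and
\begin{equation}\label{Eq_Gluing}
z_{\alpha^-}=c_{\alpha,i}+m_{\alpha,i}z_\alpha,\qquad c_{\alpha,i}\to c_\alpha,\qquad0\ne m_{\alpha,i}\to0,
\end{equation}
such that two conditions hold. In the coordinate $z_\alpha$, $g_i\to f_\alpha$ locally uniformly away from the nodes. The oscillation of $g_i$ on each neck $\{|z_\alpha|\ge1/\delta,\ |z_{\alpha^-}-c_{\alpha,i}|\le\delta\}$ tends to zero as $i\to\infty$ and then $\delta\to0$.

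\begin{proof}[Proof of Proposition~\ref{Prop_Mumford}]
The proof has five steps.

\begin{step}
Construction of finite-dimensional models.
\end{step}

The construction is a Hardy decomposition, cf.~\cite{RRS08}. Fix a tree $(f^0_\alpha,c^0_\alpha)$. Choose $\delta\le1/16$ so that, in each sphere, the closed discs of radius $4\delta$ around the nodes and around $\infty$ are disjoint. (At $\infty$ we use the coordinate $1/z_\alpha$.) We also require that the two discs at each node, and the disc at $\infty$ of the root, are mapped well inside a coordinate ball. Let $P_\alpha$ be the complement of the open discs of radius $\delta$, and $P^+_\alpha$ that of the discs of radius $\delta/2$.

The graph of $f_\alpha^0$ over a neighbourhood of $P^+_\alpha$ has a neighbourhood which is fibrewise biholomorphic to a neighbourhood of the zero section of a vector bundle \cite[Theorem 1.2 and the discussion following it]{For07}. The bundle is trivial, because the base is an open Riemann surface. Thus there is a holomorphic map $\mathcal E_\alpha(z_\alpha,\eta)$, defined for small $\eta\in\C^n$, which is an open embedding in $\eta$ and equals $f^0_\alpha$ at $\eta=0$.

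Consider the Banach space of tuples $s=(\eta_\alpha,a_\alpha,b_\alpha,c_\alpha,m_\alpha,q)$. Here $q\in\C^n$ and $c_\alpha,m_\alpha\in\C$. The functions $\eta_\alpha$, $a_\alpha$, $b_\alpha$ are holomorphic and $\C^n$--valued, with boundary values in $W^{1,2}$. They are defined on $P_\alpha$, on $\{|z_{\alpha^-}-c^0_\alpha|\le\delta\}$, and on $\{|z_\alpha|\ge1/\delta\}$ respectively, and $b_\alpha(\infty)=0$. The root has no $a_\alpha$, $c_\alpha$, $m_\alpha$. Glue the spheres by $z_{\alpha^-}=c_\alpha+m_\alpha z_\alpha$ and consider the maps
\[
\mathcal E_\alpha(z_\alpha,\eta_\alpha)\ \text{ on }P_\alpha,\qquad a_\alpha+b_\alpha\ \text{ on the neck of }\alpha,\qquad q+b_{\rm root}\ \text{ on }\{|z|\ge1/\delta\}.
\]
The last two are read in the chosen coordinate balls. Let $\lambda(s)$ be the coefficient of $1/z$ in $b_{\rm root}$. Let $\Psi(s)$ be the collection of jumps of these maps across the boundary circles of the $P_\alpha$, regarded as elements of $W^{1,2}(S^1,\C^n)$.

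On the outer circle of a neck, $b_\alpha$ is evaluated at $1/z_\alpha=m_\alpha/(z_{\alpha^-}-c_\alpha)$. On the inner circle, $a_\alpha$ is evaluated at $c_\alpha+m_\alpha z_\alpha$. Both points lie deep inside the respective discs. Hence $\Psi$ is holomorphic near the point $s^0$, with all $m_\alpha=0$, which represents the given tree. Every nearby tree $\mathbf f$ is represented by a zero $s(\mathbf f)$ of $\Psi$ near $s^0$.

The derivative of $\Psi$ at $s^0$ in the directions $(\eta,a,b)$ is, up to finite rank, a Riemann--Hilbert operator with smooth invertible coefficients. Therefore it is Fredholm. Let $O$ be a complement of its image. By the implicit function theorem, near $s^0$:
\begin{itemize}
\item $\cZ:=\Psi^{-1}(O)$ is a finite-dimensional complex manifold on which $(q,c,m)$ is a submersion;
\item every $s$ is within distance $\lesssim\|\Psi(s)\|$ of a point $s'\in\cZ$ with $q(s')=q(s)$.
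\end{itemize}
We fix countably many such models whose neighbourhoods of validity cover the space of trees.

\begin{step}
If all $m_\alpha\ne0$, then for every tangent vector $\dot s$ at $s$
\begin{equation}\label{Eq_Residue}
|\Omega_q(\dot q,\lambda(s))|\lesssim\|\Psi(s)\|\,\|\dot s\|+\|\rd\Psi(\dot s)\| .
\end{equation}
\end{step}

The sets $P_\alpha$, the necks, and the outer disc tile $S^2$. On each tile let $f$ be the map defined by $s$, let $\dot f$ be its variation, and consider the holomorphic $1$--form $\gamma:=\Omega(\dot f,\rd f)$. On a neck one may compute $\dot f$ holding either $z_\alpha$ or $z_{\alpha^-}$ fixed. The results differ by a complex multiple of $\rd f/\rd z$, so $\gamma$ is the same.

On a boundary circle of $P_\alpha$, compute $\gamma$ on both sides holding $z_\alpha$ fixed. The boundary values of $f$ depend holomorphically on $s$ in $W^{1,2}(S^1)\subset L^\infty$. So the $L^1$--norm of the jump of $\gamma$ is bounded by the right-hand side of \eqref{Eq_Residue}. The only pole of $z\gamma$ is at $\infty$, with residue $\Omega_q(\dot q,\lambda)$, and $|z|\le1/\delta$ on all the circles. The residue theorem gives \eqref{Eq_Residue}.

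\begin{step}
Construction of the submanifolds $Y$.
\end{step}

Fix a model and a connected complex submanifold $Y$. The set $\cZ_Y:=\cZ\cap q^{-1}(Y)$ is a manifold, and the points where all $m_\alpha\ne0$ are dense in it. We claim that there is a countable union $Y'\subset Y$ of complex submanifolds of smaller dimension with the following property. Every $s_0\in\cZ_Y$ with $q(s_0)\notin Y'$ has a neighbourhood in $\cZ_Y$ on which
\begin{equation}\label{Eq_Generic}
|\Omega(\xi,\lambda(s))|\lesssim|\xi|\,\|\Psi(s)\|\qquad\text{for all }\xi\in T_{q(s)}Y .
\end{equation}
This is a Bertini--Sard argument, cf.~\cite{Ver76}.

On components where $\Psi$ vanishes identically, \eqref{Eq_Generic} follows from \eqref{Eq_Residue}. On the others we use Hironaka's principalisation theorem \cite{Hir64,BM97}. Locally on $\cZ_Y$ it gives a proper modification by a manifold, covered by charts in which $\Psi$ is a monomial times a nowhere vanishing vector. Countably many such charts suffice. Restrict $q$ to each coordinate subspace of each chart, including the chart itself, and take the critical values. By the rank theorem they lie in a set $Y'$ of the required form.

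Let $\tilde s$ lie over $s_0$, with $q(s_0)\notin Y'$. Consider the coordinate vector fields of those coordinates which do not vanish at $\tilde s$. Near $\tilde s$ their images span $TY$, and the derivative of $\Psi$ along each of them is $O(\|\Psi\|)$. The fibre over $s_0$ is compact. Hence, at a dense open set of points $s$ near $s_0$, every $\xi$ has a lift $\dot s$ with $\|\dot s\|\lesssim|\xi|$ and $\|\rd\Psi(\dot s)\|\lesssim|\xi|\,\|\Psi(s)\|$. Now \eqref{Eq_Generic} follows from \eqref{Eq_Residue} and continuity.

Start with the components of $X$. For each submanifold $Y$ already chosen and each model, add the connected submanifolds making up $Y'$. This process ends after $n$ rounds. Let $Y^\circ$ be $Y$ minus all the sets $Y'$. Each point $p$ lies in $Y^\circ$ if $Y\ni p$ has minimal dimension.

\begin{step}
Let $f_i$ be as in the proposition, with $\|\delbar f_i\|_{L^2}\le\epsilon_i\to0$. Along a subsequence there are maps $g_i\in C^0\cap W^{1,2}$ which equal $f_i$ on $\{|z|\ge2\}$, satisfy $\|\delbar g_i\|_{L^2}\lesssim\epsilon_i$, and converge to a tree of spheres with $|m_{\alpha,i}|\ge\epsilon_i^2$.
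\end{step}

We regularise by penalisation, in the spirit of the selection principle \cite{CL12}. Let $g_i\in W^{1,2}(S^2,X)$ minimise
\[
g\mapsto\|\delbar g\|_{L^2}^2+\epsilon_i^2\|\rd g\|^2_{L^2}+\|g-f_i\|^2_{L^2} .
\]
This functional is coercive and weakly lower semi-continuous. Comparison with $f_i$ shows that $g_i$ has energy at most $E+1$, and that $\|\delbar g_i\|_{L^2}+\|g_i-f_i\|_{L^2}\lesssim\epsilon_i$.

Since $X$ is Kähler, $\|\delbar g\|^2_{L^2}$ is a positive multiple of the energy plus a locally constant term. So the tension field of $g_i$ is $O(|g_i-f_i|)$, and $g_i\in W^{2,2}$ by \cite{ST13} and a bootstrap. By a theorem of Qing and Tian \cite{QT97}, maps from a surface with bounded energy and $L^2$--bounded tension fields subconverge to a bubble tree, and the oscillation on the necks tends to zero. Here the limiting spheres are holomorphic, because $\delbar g_i\to0$. This is convergence in the above sense, except that bubbles may also form at $\infty$.

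Choose an annulus in $\{1<|z|<2\}$ free of bubble points. On it $g_i$ and $f_i$ converge uniformly to the same limit. Interpolate between them there with a cut-off function, and use $f_i$ further out. This adds $O(\epsilon_i)$ to $\|\delbar g_i\|_{L^2}$.

Suppose that $|m_{\alpha,i}|<\epsilon_i^2$ along a subsequence. Put $x=z_{\alpha^-}-c_{\alpha,i}$. For small $\delta$ and large $i$, the map $g_i$ sends $\{\epsilon_i\le|x|\le4\delta\}$ into a small coordinate ball. Write $g_i=g_++g_-+T$ there. On $\{\delta\le|x|\le2\delta\}$ we have $g_-+T=O(\epsilon_i)$ in $L^2$, and $g_+$ converges to $f_{\alpha^-}$. Interpolate between $g_i$ and $g_+$ on this annulus, and use $g_+$ inside. This adds $O(\epsilon_i)$ to $\|\delbar g_i\|_{L^2}$ and removes $\alpha$ and its descendants. Repeat this finitely many times.

\begin{step}
We prove the proposition.
\end{step}

Suppose that it fails at $p\in Y^\circ$. Since $\lambda$ is bounded, there are maps $f_i$ with $q_i\to p$, unit vectors $\xi_i\in T_{q_i}Y$, and numbers $\epsilon_i\to0$ such that
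\[
\|\delbar f_i\|_{L^2}\le\epsilon_i\qquad\text{and}\qquad|\Omega(\xi_i,\lambda_i)|\ge i\,\epsilon_i\log(1/\epsilon_i).
\]
Take $g_i$ and the limiting tree $\mathbf f$ from Step~4, and a model valid at $\mathbf f$. We build points $s_i$ of the model.

On $P_\alpha^+$ write $g_i=\mathcal E_\alpha(z_\alpha,\tilde\eta)$. Obtain $\eta_\alpha$ from $\tilde\eta$ by subtracting the Cauchy transform of $\del_{\bar z}\tilde\eta$, which is $O(\epsilon_i)$ in $L^2$. On each neck, enlarged by replacing $\delta$ with $2\delta$, let $a_\alpha:=(g_i)_+$ and $b_\alpha:=(g_i)_-$. On the outer disc use $f_i$ itself. Take $c_\alpha$ and $m_\alpha$ from \eqref{Eq_Gluing}.

Then $s_i\to s(\mathbf f)$, $q(s_i)=q_i$, and $\lambda(s_i)=\lambda_i$. By \eqref{Eq_CP} and $|m_{\alpha,i}|\ge\epsilon_i^2$, on a fixed annulus around each circle both holomorphic maps are $O(\epsilon_i\sqrt{\log(1/\epsilon_i)})$--close to $g_i$ in $L^2$. Their difference is holomorphic, so $\|\Psi(s_i)\|\lesssim\epsilon_i\sqrt{\log(1/\epsilon_i)}$.

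Replace $s_i$ by $s_i'\in\cZ_Y$ as in Step~1. This changes $\lambda$ and $\Psi$ by $O(\|\Psi(s_i)\|)$. Since $q(s(\mathbf f))=p\in Y^\circ$, we may apply \eqref{Eq_Generic}. It gives $|\Omega(\xi_i,\lambda_i)|\lesssim\epsilon_i\sqrt{\log(1/\epsilon_i)}$, a contradiction.
\end{proof}

\section{Typical points of the bubbling locus}

From now on $(u,\nu)$ is a Fueter limit for $(\bv,H)$ with $\nu\ne0$. The special form of $H$ is used only in Section~\ref{Sec_Proof}.

Set $\omega_a:=g(I_a\cdot,\cdot)$. The periods of $(\omega_1,\omega_2,\omega_3)$ on a sphere as in (W3) form a non-zero multiple of $\xi$. So only countably many $\xi$ occur. Rotating $(v_a)$ and $(I_a)$ simultaneously does not change $\fF$. We may therefore assume that the set $\Gamma_1$ of points of $S$ at which $\nu$ has the tangent line $\R v_1$ satisfies $\nu(\Gamma_1)>0$. Set
\[
\mu':=\mu-\nu\lfloor\Gamma_1,\qquad J:=-I_1,\qquad\omega:=-\omega_1,\qquad\Omega:=\omega_2-i\omega_3,\qquad\theta:=\theta^2+i\theta^3,
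\]
where $(\theta^a)$ is the dual coframe. Then $\Omega$ is a holomorphic symplectic form on $(X,J)$, and we apply Proposition~\ref{Prop_Mumford} to it.

Choose a flow box $(t,z')$ with $v_1=\del_t$ which carries positive measure of $\Gamma_1$. In it $\theta=A(t,z')\,\rd z'$, where $A$ is a real-linear isomorphism. The \textbf{coordinates at $(x,r)$}, for $x=(t_x,z'_x)$, are
\[
\big((t-t_x)/r,\ A(t,z_x')(z'-z_x')/r\big).
\]
We denote them by $(t,z)$ again. The \textbf{axis} $\{z=0\}$ is the integral curve of $v_1$ through $x$. When working at $(x,r)$ we rescale the frames and the measures accordingly, so that $\mu(Q_2)\lesssim1$. Then
\[
\theta=\rd z+O(r|z|),\qquad v_1=\del_t+O(r|z|),
\]
and the frame is $O(r)$--close in every $C^l$--norm to a constant frame. With $h:=r\nabla H$,
\[
\fF u_i=h(u_i)+e_i,\qquad\text{where }\|e_i\|_{L^2(Q_2)}\to0\text{ as }i\to\infty .
\]

Let $\psi\colon T_xM\to T_yX$ be linear, $\psi_a:=\psi(v_a)$, and $f:=\sum I_a\psi_a$. Then
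\begin{equation}\label{Eq_Solve}
\psi_1-I_3\psi_2+I_2\psi_3=-I_1f .
\end{equation}
Writing $\delbar$ for the $J$--antilinear part along the slices $\{t=\text{const}\}$, it follows that
\begin{gather}
\Re(\theta\wedge\psi^*\Omega)=-\big(|\psi_1|^2+\langle I_1f,\psi_1\rangle\big)\vol,\label{Eq_Calibration}\\
|\delbar\psi|\lesssim|\psi(\del_t)|+r|z||\psi|+|f| .\label{Eq_Dbar}
\end{gather}
For a Lipschitz function $\zeta(z)\ge0$ with compact support, define the \textbf{flux} $\Phi_i(t):=\int_{\{t\}\times\C}\zeta\,u_i^*\omega$. Since $\omega$ is a Kähler form,
\begin{gather}
|\Phi_i(t)-\Phi_i(t')|\lesssim\int_{[t,t']\times\C}|\rd\zeta||\del_tu_i||\rd u_i|,\label{Eq_Flux}\\
\int_{\{t\}\times\C}\zeta|\rd u_i|^2\lesssim|\Phi_i(t)|+\int_{\{t\}\times\C}\zeta\big(|\del_tu_i|^2+|\delbar u_i|^2\big).\label{Eq_Slice}
\end{gather}
In particular, $\Phi_i$ is uniformly bounded if $\zeta$ is a fixed cut-off function.

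After passing to a subsequence, $|\nabla_1u_i|^2\vol\wto\mathsf e$ and $|\nabla_1u_i||\rd u_i|\vol\wto\mathsf m$.

\begin{prop}\label{Prop_Typical}
We have $\mathsf e\le\mu'$, and $\mathsf m(T)^2\le\mathsf e(T)\mu'(T)$ for all Borel sets $T$. Moreover, there is a compact set $\Gamma_0\subset\Gamma_1$ in the flow box, with $\nu(\Gamma_0)>0$, such that the following hold at $(x,r)$ as $r\to0$, uniformly in $x\in\Gamma_0$:
\begin{gather}
\mu'(Q_2)+\int_{Q_2}|z|\,\rd\mu\to0,\label{Eq_G1}\\
\sup_{\rho>0}\ \limsup_{s\downarrow0}\frac1s\,\mu\big(\{|t|\le s,\ \rho\le|z|\le1\}\big)\to0 .\label{Eq_G2}
\end{gather}
\end{prop}

\begin{proof}
The measures $\mu'$ and $\nu\lfloor\Gamma_1$ are mutually singular, and the latter is rectifiable with tangent $v_1$. So \eqref{Eq_G1} holds at $\nu$--almost every $x\in\Gamma_1$.

By Lebesgue's differentiation theorem, for almost every $t_0$ the $z'$--projections of $s^{-1}\mu\lfloor\{|t-t_0|\le s\}$ converge weakly to a finite measure $\mu_{t_0}$. By the area formula this applies to $t_0=t_x$ for $\nu$--almost every $x\in\Gamma_1$. The expression in \eqref{Eq_G2} is then at most $\mu_{t_x}(\{0<|z'-z'_x|\le cr\})$, which tends to zero. Egorov's theorem provides $\Gamma_0$.

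For a cut-off function $\chi$ on $Q$ we have $\int\rd(\chi z)\wedge u_i^*\Omega=0$. By \eqref{Eq_Calibration} this gives $\mathsf e(Q_{1/2})\lesssim\int_Q|z|\,\rd\mu+r$. Hence $\mathsf e$ has density zero with respect to $\nu$ almost everywhere on $\Gamma_1$. Since $\mathsf e\le\mu$, we conclude that $\mathsf e(\Gamma_1)=0$ and $\mathsf e\le\mu'$. By Cauchy--Schwarz, $\mathsf m(T)^2\le\mathsf e(T)\mu(T)$. Apply this to $T\cap\Gamma_1$ and to $T\setminus\Gamma_1$.
\end{proof}

\section{Linearisation along the bubbling locus}\label{Sec_Linear}

Set $d:=N+3$. Whenever a submanifold $Y$ and a point $p\in Y^\circ$ have been chosen, we also fix a holomorphic chart centred at $p$ in which $Y$ is a linear subspace. The superscript $\perp$ denotes the component normal to $Y$ in this chart.

\begin{definition}\label{Def_Close}
A \textbf{background} at $(x,r)$ is a smooth map $w\colon\bar Q\to X$ which either is constant or takes values in this chart. Set
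\[
\varrho(w):=\fF w-h(w)\qquad\text{and}\qquad\sigma(w):=\|\rd w\|_{C^1(Q)}\log^2(1/r).
\]
We say that $w$ is \textbf{$F$--close} at $(x,r)$ if $F\ge r^d$ and:
\begin{enumerate}[(a)]
\item $\|u-w\|_{L^2(Q)}\le F$, and $|z||u-w|\le F$ on $Q\setminus S$;
\item $S\cap Q\subset\{|z|\le F\}$;
\item $|\varrho(w)|\le F$;
\item $\sigma(w)\le1$, and $|\del_tw^\perp|+\sigma(w)|w^\perp|\le F$ along the axis.
\end{enumerate}
Condition (d) is void for constant $w$.
\end{definition}

The next result is the core of the proof.

\begin{prop}\label{Prop_Linear}
Let $x_j\in\Gamma_0$ converge, let $r_j,F_j\to0$, and let $w_j$ be $F_j$--close at $(x_j,r_j)$. Suppose that $w_j\to p$ uniformly. Suppose also that either all $w_j$ are constant, or $p\in Y^\circ$ is the centre of the chart. Then, along a subsequence, $V_j:=(u-w_j)/F_j$ converges to a map $V\colon Q_{1/2}\to T_pX$ in the sense that
\[
\|V_j-V\|_{L^2(Q_{1/2})}+\sup_{Q_{1/2}\setminus S}|z||V_j-V|\to0 .
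\]
Moreover, $S\cap Q_{1/2}\subset\{|z|\le o(F_j)\}$ and
\[
\sD V=-\varrho_\infty .
\]
Here $\varrho_\infty$ is the weak-$*$ limit of $\varrho(w_j)/F_j$, and $\sD:=\sum I_a(p)\nabla_a$ is the Dirac operator of the limiting constant frame.
\end{prop}

\begin{proof}
We omit the index $j$ and write $o(1)$ for quantities tending to zero as $j\to\infty$. Assertions about $u_i$ are meant for fixed $j$ and sufficiently large $i$.

Choose a holomorphic Darboux chart centred at $p$. Extend it to a smooth embedding $X\subset\C^n\times\C^{n'}$ such that $X$ meets the ball of radius $3$ exactly in the ball of $\C^n\times\{0\}$. Let $\Omega_0$ be the constant complex bilinear form, pulled back from $\C^n$, which agrees with $\Omega$ there.

We may work in this embedding. Indeed, up to a linear map, a change of embedding alters $u-w$ by $O(|u-w|^2)+o(1)|u-w|$. Once the convergence is known in one embedding, this error is $o(F)$ in both norms, because $u-w$ is bounded and $|u-w|\lesssim F/|z|$.

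\begin{step}
Estimates outside a thin tube.
\end{step}

Set $\phi:=u-w$ and $\phi_i:=u_i-w$. Call $\cC:=\{|u_i|\ge2\}$ the \textbf{core}. On it $|\phi_i|\ge1$. Outside the core, $\rd\phi_i$ takes values in $\C^n=T_{u_i}X$, and
\begin{equation}\label{Eq_Difference}
\sum_aI_a(u_i)\nabla_a\phi_i=-\varrho(w)+e_i+o(1)|\phi_i| .
\end{equation}
The same holds for $u$ and $\phi$, without the term $e_i$.

Let $R:=K_0F$, where $K_0$ is a large constant. By (a) and (b), on $\{|z|\ge R/2\}$ we have $|\phi|\lesssim1/K_0$, and $u_i\to u$ locally in $C^1$. So $\cC\cap Q_{0.9}$ lies in $\{|z|<R\}$, and outside this tube \eqref{Eq_Difference} is a small perturbation of $\sD$. Let $B$ be the ball of radius $\rho=|z|/100$ around a point of $Q_{0.9}$ with $|z|\ge R$. The interior $L^2$-- and $L^4$--estimates give
\begin{equation}\label{Eq_Interior}
\sup_B|\phi|+\rho^{1/4}[\phi]_{C^{1/4}(B)}+\rho^{-1/2}\|\rd\phi\|_{L^2(B)}\lesssim\rho^{-3/2}\|\phi\|_{L^2(2B)}+\rho F .
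\end{equation}
Set
\[
G_0:=|z||\rd\phi_i|+|\phi_i|+F+|e_i|,\qquad G:=|\del_t\phi_i|+G_0,\qquad\kappa(t):=\|G(t,\cdot)\|_{L^2(D_{0.8})} .
\]
Sum the square of \eqref{Eq_Interior} over a Whitney cover, and use $\mu(Q)\lesssim1$ inside the tube. This gives
\begin{equation}\label{Eq_G0}
\|G_0\|_{L^2(Q_{0.9})}\lesssim F .
\end{equation}
By \eqref{Eq_Dbar} and \eqref{Eq_Difference},
\begin{equation}\label{Eq_Good}
|\del_{\bar z}\phi_i|\lesssim G\ \text{ outside }\cC,\qquad|\del_tu_i|+|\delbar u_i|\lesssim G+o(1)\ \text{ everywhere}.
\end{equation}

\begin{step}
For $|t|<0.9$ let $\dot w:=\del_tw(t,0)$ and $\lambda:=\frac1{2\pi i}\oint_{|z|=R}\phi_i(t,z)\,\rd z$. Then
\begin{equation}\label{Eq_LinearTerm}
|\Omega_0(\dot w,\lambda)|\lesssim F\kappa(t).
\end{equation}
\end{step}

We have $|\lambda|\lesssim F$ and $\kappa\gtrsim F$. So we may assume that $\kappa\le\|\rd w\|_{C^1}\le\log^{-2}(1/r)$. In particular, $w$ is not constant. By \eqref{Eq_Slice} and \eqref{Eq_Good}, the energy of $u_i(t,\cdot)$ on $D_{3/4}$ is bounded. By (d) there are $q\in Y$ and $\xi\in T_qY$ with
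\[
|q-w(t,0)|\lesssim|w^\perp(t,0)|,\qquad|\xi-\dot w|\lesssim F,\qquad|\xi|\lesssim\|\rd w\|_{C^1} .
\]

On $\{R\le|z|\le3/4\}$ write $\phi_i=\phi_++\phi_-+T$. By (a), $\phi_+$ is $O(F)$ in $C^1(D_{1/2})$. Furthermore $\phi_-=\lambda/z+O(|z|^{-2})$, and $|\phi_-|\lesssim F/|z|$ for $|z|\ge2R$. Define $f\colon S^2\to X$ to be $u_i(t,\cdot)$ on $D_{2R}$ and $q+\phi_-$ outside $D_{3R}$. In between, interpolate in the Darboux chart with a cut-off function. There the two maps differ by $(w-q)+\phi_++T$.

Note that $\log(1/R)\le\log(1/F)\lesssim\log(1/r)$. By \eqref{Eq_CP} and \eqref{Eq_Good},
\[
\|\delbar f\|_{L^2}\lesssim\kappa\sqrt{\log(1/r)}+|w^\perp(t,0)|,
\]
and the energy of $f$ is bounded. Apply Proposition~\ref{Prop_Mumford} to $f(3R\,\cdot)$ with $\epsilon=F$. Together with (d) it gives
\[
|\Omega_0(\xi,\lambda)|\lesssim R\,\|\rd w\|_{C^1}\log^2(1/r)\big(\kappa+|w^\perp(t,0)|\big)\lesssim F(\kappa+F).
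\]
Since $|\Omega_0(\xi-\dot w,\lambda)|\lesssim F^2$, this proves \eqref{Eq_LinearTerm}.

\begin{step}
$\|G\|_{L^2(Q_{0.8})}\lesssim F$.
\end{step}

Consider the closed $2$--form
\[
W:=u_i^*\Omega-\Omega_0(\rd w\wedge\rd u_i)+w^*\Omega_0,
\]
where $\Omega_0(\rd w\wedge\rd u_i)(\del,\del'):=\Omega_0(\del w,\del'u_i)-\Omega_0(\del'w,\del u_i)$. Outside the core $W=\phi_i^*\Omega_0$. On the core $G_0\ge1$.

Since $\Omega$ has type $(2,0)$, every component of its pull-back contains a $t$--derivative or a $\delbar$--derivative. So \eqref{Eq_Good} gives
\begin{equation}\label{Eq_W}
|z||W|\lesssim G_0G,\qquad\text{and}\qquad|z||u_i^*\Omega|\lesssim G_0G\ \text{ on }\cC .
\end{equation}
Apply \eqref{Eq_Calibration} to $\psi=\rd\phi_i$ outside the core and to $\psi=\rd u_i$ on the core. In both cases $f=O(G_0)$ and $\psi_1=\del_t\phi_i+O(G_0)$. By \eqref{Eq_W}, replacing $\theta$ with $\rd z$ costs $O(G_0G)$.

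On the core it remains to consider the last two terms of $W$. The term $w^*\Omega_0$ is $O(G_0^2)$. In the other only the $(\del_t,\del_{\bar z})$--component contributes, and it equals
\[
\Omega_0(\del_tw,\del_{\bar z}u_i)-\Omega_0(\del_{\bar z}w,\del_tu_i)=\Omega_0(\dot w,\del_{\bar z}\phi_i)+O(G_0G).
\]
Here we used $|\del_tw-\dot w|\lesssim|z|$. Altogether,
\[
-\Re(\rd z\wedge W)\ge\big(c^{-1}|\del_t\phi_i|^2-cG_0G\big)\vol+1_{\cC}\Re\big(\Omega_0(\dot w,\del_{\bar z}\phi_i)\,\rd z\wedge\rd t\wedge\rd\bar z\big).
\]
On each slice, Stokes' theorem and \eqref{Eq_Good} show that
\[
\int_{\cC\cap D_R}\del_{\bar z}\phi_i=\pi\lambda-\int_{D_R\setminus\cC}\del_{\bar z}\phi_i=\pi\lambda+O(R\kappa).
\]
So, by \eqref{Eq_LinearTerm}, the integral of the last term over a slice is $O(F\kappa)$.

Let $\chi=\chi_1(t)\chi_2(z)$ be a cut-off function supported in $Q_{0.9}$ which equals $1$ on $Q_{0.8}$. The identity $\int\rd(\chi^2z)\wedge W=0$ and \eqref{Eq_W} yield
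\[
\int\chi^2G^2\lesssim\int_{Q_{0.9}}G_0^2+\int\chi G_0G+F\int\chi_1^2\kappa\,\rd t .
\]
Since $\int\chi_1^2\kappa^2\,\rd t\le\int\chi^2G^2$, the claim follows from \eqref{Eq_G0} and Young's inequality.

\begin{step}
Along a subsequence, $V_j\to V$ in $C^0([-0.7,0.7],L^2(D_{0.7}))$, and $\sD V=-\varrho_\infty$.
\end{step}

By lower semi-continuity, $\bar G:=|\del_t\phi|+|z||\rd\phi|+|\phi|+F$ satisfies $\|\bar G\|_{L^2(Q_{0.8})}\lesssim F$. Thus the $V_j$ are bounded and equicontinuous as $L^2(D_{0.8})$--valued functions of $t$.

Almost everywhere, $|\del_{\bar z}\phi|\lesssim\bar G+|\phi||\rd\phi|$. This follows from \eqref{Eq_Dbar} and \eqref{Eq_Difference} where $|u|<2$, and it is trivial elsewhere. Let $\zeta$ be a cut-off function on $D_{0.8}$ which equals $1$ on $D_{0.7}$. On almost every slice, the Calderón--Zygmund and Sobolev inequalities give
\[
\|\zeta\phi\|_{W^{1,4/3}}\lesssim\|\bar G\|_{L^2}+\|\zeta\phi\|_{L^4}\|\rd\phi\|_{L^2}\lesssim\|\bar G\|_{L^2}+\|\zeta\phi\|_{W^{1,4/3}}\|\rd\phi\|_{L^2} .
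\]
By \eqref{Eq_G1}, $\|\rd\phi\|_{L^2(Q)}=o(1)$. So the last term can be absorbed outside a set of $t$ of measure $o(1)$. Hence every interval contains times $t_j$ for which $V_j(t_j,\cdot)$ is bounded in $W^{1,4/3}(D_{0.7})$, and thus precompact in $L^2$. The Arzelà--Ascoli theorem gives the convergence.

The $\C^{n'}$--component of $\phi$ vanishes for $|z|\ge R$, so $V$ takes values in $\C^n=T_pX$. The $\C^n$--component $\phi'$ satisfies, almost everywhere,
\[
\sum_aI_a(w)\nabla_a\phi'=-\varrho(w)+O(|\phi||\rd\phi|)+o(1)|\phi| .
\]
Now $\int|\phi||\rd\phi|\lesssim F\|\rd\phi\|_{L^2}=o(F)$, and $w\to p$ in $C^1$. Divide by $F$ and pass to the limit in the sense of distributions. This gives the equation for $V$. In particular, $V$ is locally bounded.

\begin{step}
For every $\epsilon>0$ and large $j$, the set $\{|t|\le1/2,\ 4\epsilon F\le|z|\le R\}$ is disjoint from $S$, and $|z||\rd\phi|=o(1)$ on it.
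\end{step}

Let $\zeta$ equal $1$ for $2\epsilon F\le|z|\le0.6$ and vanish for $|z|\le\epsilon F$ and for $|z|\ge0.7$. We estimate the variation \eqref{Eq_Flux} of the flux over $|t|\le0.7$. The outer annulus contributes $o(1)$, by \eqref{Eq_G1}.

The inner annulus lies in $T:=\{|t|\le0.7,\ |z|\le2\epsilon F\}$. Since $|\nabla_1u_i|\lesssim G+1$, Step~3 gives $\mathsf e(T)\lesssim F^2$. By Proposition~\ref{Prop_Typical}, the contribution of $T$ in the limit $i\to\infty$ is at most a constant times
\[
\frac{\mathsf m(T)}{\epsilon F}+r\mu(Q)\lesssim\frac{\mu'(Q)^{1/2}}{\epsilon}+r=o(1).
\]
By \eqref{Eq_G2}, the average of $|\Phi_i|$ over a sufficiently short interval around $t=0$ is $o(1)$. Therefore $\Phi_i(t)=o(1)$ uniformly for $|t|\le0.7$.

Let $B$ be the ball of radius $\rho=|z|/100$ around a point of the set in question. Integrate \eqref{Eq_Slice} over an interval of length $2\rho$, and use \eqref{Eq_Good} and Step~3. We obtain
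\[
\rho^{-1}\mu(B)\lesssim o(1)+F^2/\rho=o(1).
\]
The claim follows from (W2).

\begin{step}
We prove the proposition.
\end{step}

Step~5 and (b) give the assertion about $S$. It remains to bound $|z||V_j-V|$. Fix small $\delta,\epsilon>0$.

On $\{|z|\ge\delta\}$ the convergence is uniform, by \eqref{Eq_Interior}. For $R\le|z|\le\delta$, \eqref{Eq_Interior} and Step~4 give
\[
|z||V_j|\lesssim\sup_{|t|\le0.6}\|V_j(t,\cdot)\|_{L^2(D_{2\delta})}+\delta^2\lesssim\delta+o(1).
\]
This bound extends to $4\epsilon F\le|z|\le R$, because by Step~5 the oscillation of $\phi$ along radial segments in this region is $o(1)$. For $|z|\le4\epsilon F$ we have $|z||V_j|\lesssim\epsilon$, since $X$ is compact. Finally, $|z||V|\lesssim\delta$ for $|z|\le\delta$. Let $j\to\infty$ and then $\delta,\epsilon\to0$.
\end{proof}

\section{Values of the limit on the bubbling locus}\label{Sec_Values}

A map in $W^{1,2}(\R^3)$ need not have a trace on a line. The linearisation provides one for $u$, with a linear estimate.

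\begin{prop}\label{Prop_Trace}
There are $\epsilon_*,c>0$ with the following property. Let $x\in\Gamma_0$ and $r,F\le\epsilon_*$. Let $w$ be $F$--close at $(x,r)$, and either constant or $\epsilon_*$--close to the centre $p$ of the chart. Then $u$ has a Lebesgue value $u(x)$ at $x$, and
\[
|u(x)-w(x)|\le cF .
\]
If $w$ is constant, then the constant map $u(x)$ is $c\rho^{1/2}F$--close at $(x,\rho r)$ for all $\rho\le1$, and $\epsilon_*$ and $c$ do not depend on the choice of $p$ and $Y$.
\end{prop}

\begin{proof}
We write $w+b$ for the translate of $w$ by a vector $b$ in the chart. If $w$ is constant, it means a constant map at distance at most $|b|$ from $w$.

The limits in Proposition~\ref{Prop_Linear} satisfy $\|V\|_{L^2}\le1$ and $|\sD V|\le1$. Hence $\|V\|_{C^{3/4}(Q_{1/3})}$ is uniformly bounded. Thus there is $c_0$ such that, for every sufficiently small $\tau>0$, the following holds once $\epsilon_*$ is small. For some $|b|\le c_0F$, the background $w+b$ satisfies (a) and (b) at $(x,\tau r)$ with $\tau^{1/2}F$ in place of $F$. Indeed, along a sequence of counterexamples with $\epsilon_*\to0$, the choice $b=FV(0)$ would give these bounds with $(c\tau^{3/4}+o(1))F$.

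On the other hand, pass from $r$ to $\rho r$. This multiplies $\varrho$ and $\del_tw^\perp$ by $\rho$, and it multiplies $\sigma$ by at most $\rho^{0.9}$ if $r\le e^{-20}$. Translation by $b$ changes $\varrho(w)$ and $w^\perp$ by $O(|b|)$. Consequently,
\begin{equation}\label{Eq_cd}
w+b\ \text{ satisfies (c) and (d) at }(x,\rho r)\text{ with }O\big(\rho^{0.9}(F+|b|)\big)\text{ in place of }F .
\end{equation}

Fix $\tau$ small and iterate. We obtain $b_l$, with $b_0=0$ and $|b_{l+1}-b_l|\le c_0\tau^{l/2}F$, such that $w+b_l$ is $\tau^{l/2}F$--close at $(x,\tau^lr)$. At each stage (c) and (d) follow from \eqref{Eq_cd} applied to the original $w$, since $|b_l|\le2c_0F$. The $b_l$ converge, and the assertions follow.
\end{proof}

By \eqref{Eq_G1}, (W2), and Poincaré's inequality, some constant map is $o(1)$--close at $(x,r)$ as $r\to0$, uniformly in $x\in\Gamma_0$. So $u(x)$ is defined for all $x\in\Gamma_0$, and
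\begin{equation}\label{Eq_Start}
\text{the constant map }u(x)\text{ is }O(r^{1/2})\text{--close at }(x,r).
\end{equation}
Since the sets $Y^\circ$ cover $X$, we can fix $Y$ such that
\[
\Gamma_Y:=\{x\in\Gamma_0:u(x)\in Y^\circ\}
\]
has positive $\nu$--measure. We fix a point $x_0\in\Gamma_Y$ at which $\Gamma_Y$ has $\nu$--density one and the tangent measure of $\mu$ is a positive multiple of length on the axis. From now on
\[
p:=u(x_0).
\]
A \textbf{polynomial background} is one given, in the coordinates at $(x_0,r)$ and in the chart at $p$, by a real polynomial of degree at most $d$.

\begin{prop}\label{Prop_Constraint}
In Proposition~\ref{Prop_Linear} suppose that $x_j=x_0$ and that the $w_j$ are polynomial backgrounds converging to $p=u(x_0)$. Then $V^\perp(t,0)$ is a polynomial of degree at most $d$ for $|t|\le1/4$, with $|\del_tV^\perp|\le1$. The polynomials $w_j^\perp(t,0)/F_j$ converge to $-V^\perp(t,0)$.
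\end{prop}

\begin{proof}
Let $y=(t,0)$ with $|t|\le1/4$. By the choice of $x_0$ there are $y_j\in\Gamma_Y$ whose coordinates at $(x_0,r_j)$ converge to $y$. Since $y_j\in S$, the axis through $y_j$ lies within $o(F_j)$ of the axis through $x_0$.

Fix a small $\rho>0$. For large $j$, the background $w_j+F_jV(y)$ is $O(\rho^{1/2}F_j)$--close at $(y_j,\rho r_j)$. Conditions (a) and (b) follow from Proposition~\ref{Prop_Linear} and the Hölder bound for $V$. Conditions (c) and (d) follow as in \eqref{Eq_cd}, because moving the axis changes $w_j$ and $\rd w_j$ along it by $o(F_j)$. Proposition~\ref{Prop_Trace} now gives
\[
|u(y_j)-w_j(y_j)-F_jV(y)|\lesssim\rho^{1/2}F_j .
\]
We have $u(y_j)^\perp=0$. By (d), $w_j^\perp(y_j)=w_j^\perp(y)+o(F_j)$. Since $\rho$ is arbitrary, $w_j^\perp(y)/F_j\to-V^\perp(y)$. Pointwise convergence of polynomials of bounded degree implies convergence of their coefficients. The bound on the derivative comes from (d).
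\end{proof}

\section{Absence of necks}\label{Sec_Necks}

Proposition~\ref{Prop_Constraint} says nothing if $Y$ is open. We exclude this case by showing that bubbles cannot stay away from $p$. This takes the place of the attachment hypothesis in \cite{Rze26}. The use of Hardy spaces follows \cite{BT19}.

\begin{prop}\label{Prop_Neck}
$\dim Y<\dim X$.
\end{prop}

\begin{proof}
Suppose that $Y$ is open. By Proposition~\ref{Prop_Typical}, \eqref{Eq_Start}, and the choice of $x_0$, there are $r_j\to0$ and $i(j)$ such that the maps $\tilde u_j:=u_{i(j)}$, in the coordinates at $(x_0,r_j)$, have the following properties:
\begin{itemize}
\item $\tilde u_j\to p$ in $L^2(Q)$ and in $C^1(Q\cap\{|z|\ge1/2\})$;
\item $\int_Q|\rd\tilde u_j|^2$ is bounded, and $\int_{Q_{1/2}}|\rd\tilde u_j|^2$ is bounded away from zero;
\item $\kappa_j(t):=\int_{\{t\}\times D_1}|\del_t\tilde u_j|^2+|\delbar\tilde u_j|^2$ tends to zero in $L^1(-1,1)$ and almost everywhere.
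\end{itemize}
By \eqref{Eq_Slice}, for some constant $E$,
\begin{equation}\label{Eq_SliceBound}
\int_{\{t\}\times D_{3/4}}|\rd\tilde u_j|^2\le E(1+\kappa_j(t)).
\end{equation}

There is a neighbourhood $U$ of $p$ which meets no non-constant holomorphic sphere of energy at most $2E$. Indeed, such a sphere can be parametrised as in Proposition~\ref{Prop_Mumford} with $\lambda\ne0$. Letting $\epsilon\to0$ in \eqref{Eq_Mumford} gives $\Omega(\cdot,\lambda)=0$, which is absurd. Fix balls $p\in B'\Subset B''\Subset U$.

\begin{step}
The energy of $\tilde u_j$ in $Q_{3/4}\cap\tilde u_j^{-1}(B'')$ tends to zero.
\end{step}

By \eqref{Eq_SliceBound} and dominated convergence it suffices to prove this on each slice with $\kappa_j(t)\to0$. Cut the slice off to the constant $p$ near $|z|=3/4$. This gives maps $f_j\colon\C\to X$ of energy at most $2E$ with $\|\delbar f_j\|_{L^2}\to0$.

Let $\chi\in C_c^\infty(U)$ be non-negative and equal to $1$ on $B''$. Write $\chi\omega=\sum a_{kl}\,\rd y^k\wedge\rd y^l$ with $a_{kl}\in C^\infty_c(U)$ and smooth functions $y^k$ on $X$. By \cite{CLMS93}, the Jacobian of two $W^{1,2}$--functions lies in the Hardy space, with norm bounded by the product of the $L^2$--norms of their gradients. By duality with $\rm BMO$,
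\[
\int\chi(f_j)|\rd f_j|^2\lesssim\Big|\int f_j^*(\chi\omega)\Big|+o(1)\lesssim\sum\|a_{kl}(f_j)\|_{\rm BMO}+o(1).
\]
Suppose that one of these norms does not tend to zero. Rescale discs of definite mean oscillation to the unit disc, as in \cite{BC85}. A weak limit is a weakly holomorphic map $f\colon\C\to X$ of energy at most $2E$ for which $a_{kl}(f)$ is not constant. It is weakly harmonic, hence smooth \cite{Hel02}, and it extends to a holomorphic sphere. This sphere is non-constant and meets $U$, a contradiction.

\begin{step}
Let $\varphi\in C^\infty(X)$ vanish near $p$ and equal $1$ outside $B'$. Then $\varphi(\tilde u_j)\to0$ in $W^{2,1}_{\rm loc}(Q_{3/4})$.
\end{step}

Here we use the rescaled frames $\bv_{i(j)}$ and Hamiltonians $H_{i(j)}$, for which the equation is exact. Set $\beta_a:=\rd\varphi\circ I_a$. By \eqref{Eq_Solve} and its cyclic permutations,
\[
*\,\rd\big(\varphi(\tilde u_j)\big)=-\sum_a\theta^a\wedge\tilde u_j^*\beta_a-\sum_a\beta_a(h)\,{*\theta^a},
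\]
and therefore
\[
\rd*\rd\big(\varphi(\tilde u_j)\big)=\sum_a\theta^a\wedge\tilde u_j^*\rd\beta_a+O\big(r_j(1+|\rd\tilde u_j|)\big).
\]
Each $\rd\beta_a$ is a sum of forms $\rd b\wedge\rd y$, where $b\in C_c^\infty(B'')$ vanishes at $p$. By Step~1, $b(\tilde u_j)$ and $\varphi(\tilde u_j)$ tend to zero in $W^{1,2}(Q_{3/4})$.

Let $\chi\in C^\infty_c(Q_{3/4})$. Move $\chi$ and the coefficients of $\theta^a$ inside the factor $\rd b(\tilde u_j)$. Then $\Delta(\chi\varphi(\tilde u_j))$ is a sum of Jacobians which tend to zero in the Hardy space, by \cite{CLMS93}, and of compactly supported terms which tend to zero in $L^{3/2}$. Hence it tends to zero in the local Hardy space $h^1$. Pseudo-differential operators of order zero are bounded on $h^1$ \cite{Gol79}, and the metrics converge smoothly. So $\chi\varphi(\tilde u_j)\to0$ in $W^{2,1}$.

\begin{step}
We derive a contradiction.
\end{step}

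A compactly supported function on $\R^2$ is bounded by the $L^1$--norm of its mixed second derivative. By Step~2,
\[
\int_{-1/2}^{1/2}\sup_{D_{1/2}}|\varphi(\tilde u_j)|\,\rd t\to0 .
\]
Thus $\tilde u_j$ maps $\{t\}\times D_{1/2}$ into $B'$ for all $|t|<1/2$ outside a set of measure $o(1)$. The energy on these slices tends to zero by Step~1. The energy on the remaining slices tends to zero by \eqref{Eq_SliceBound}. This contradicts the lower bound for the energy in $Q_{1/2}$.
\end{proof}

\section{Lacunary perturbations}\label{Sec_Proof}

Now let $H=H_0+\Lambda$, with $\Lambda$ as in \eqref{Eq_Lambda}. Let $H^j$ be the sum of $H_0$ and the first $j-1$ terms of $\Lambda$. At $(x_0,r)$ set
\[
h^j:=r\nabla H^j\qquad\text{and}\qquad\varrho^j(w):=\fF w-h^j(w).
\]
Then $|h-h^j|\lesssim r\epsilon_j$. If $r\le1/k_{j-1}$, then $h^j$ is $O(r)$ in each $C^l(Q\times X)$, uniformly in $j$.

\begin{definition}
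A \textbf{$j$--approximation at scale $r$} is a pair $(w,F)$, where $w$ is a polynomial background which is $F$--close at $(x_0,r)$ and $\|\varrho^j(w)\|_{C^{d+1}(Q)}\le F$.
\end{definition}

\begin{prop}\label{Prop_Decay}
There are $\tau,\delta\in(0,1/2)$ and $c>0$ with the following property. Let $(w,F)$ be a $j$--approximation at scale $r\le\min\{\delta,1/k_{j-1}\}$ with
\[
|w-p|\le\delta,\qquad F+\|\rd w\|_{C^1}\le r^{1/4},\qquad r\epsilon_j\le\delta F .
\]
Then there is a polynomial background $w'$, with $\|w'-w\|_{C^2(Q)}\le cF$, such that $(w',F')$ is a $j$--approximation at scale $\tau r$ whenever $F'\ge\max\{\tau^dF,\ \tau r\epsilon_j/\delta\}$.
\end{prop}

\begin{proof}
We fix $\tau$ and $c$ below, in terms of constants which do not depend on the sequence. Consider a sequence of counterexamples with $\delta\to0$, and apply Proposition~\ref{Prop_Linear}.

Since $r\epsilon_j/F\to0$, the maps $\varrho^j(w)/F$ converge to $\varrho_\infty$. By the Arzelà--Ascoli theorem the convergence holds in $C^d$, and $\varrho_\infty$ is bounded in $C^{d,1}$. By Schauder theory, $\|V\|_{C^{d+1}(Q_{1/4})}\lesssim1$. Let $\Pi$ be the Taylor polynomial of $V$ at $0$ of degree $d$, and set $w':=w+F\Pi$. This determines $c$.

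At scale $\tau r$, conditions (a) and (b) hold for $w'$ with $(O(\tau^{d+1})+o(1))F$ in place of $F$. By Proposition~\ref{Prop_Constraint}, $\Pi^\perp=V^\perp$ on the axis. So $(w')^\perp=o(F)$ in $C^1$ along the axis. Also $\sigma(w')=o(1)$. This gives (d).

Since $w\to p$ and $h^j\to0$ smoothly, and the frames converge,
\[
\varrho^j(w')/F=\varrho^j(w)/F+\sD\Pi+o(1)\qquad\text{in }C^{d+1}(Q).
\]
The polynomial $-\sD\Pi$ is the Taylor polynomial of $\varrho_\infty$ of degree $d-1$. So the left-hand side is bounded in $C^{d+1}$, and its derivatives of order less than $d$ at $0$ tend to zero. Passing to scale $\tau r$ replaces $\varrho^j(w')$ by $\tau\varrho^j(w')(\tau\,\cdot)$. The $C^{d+1}$--norm of this is at most $(O(\tau^{d+1})+o(1))F$.

Choose $\tau$ so small that all the terms $O(\tau^{d+1})$ are at most $\tau^d/4$. At scale $\tau r$ we then have $|\varrho(w')|\le\tau^dF/2+O(\tau r\epsilon_j)\le F'$, which is (c). So the terms of the sequence are eventually not counterexamples.
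\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_B}]
Suppose that $\nu\ne0$, and let $x_0$, $p$, and $Y$ be as above.

\begin{step}
Approximation at the scale of the $j$--th oscillation.
\end{step}

Let $j$ be large. Set $r_0:=1/k_{j-1}$, $w_0:=p$, and $F_0:=c_1r_0^{1/2}$. By \eqref{Eq_Start}, $(w_0,F_0)$ is a $j$--approximation at scale $r_0$ if $c_1$ is a sufficiently large constant. Put
\[
r_l:=\tau^lr_0\qquad\text{and}\qquad F_l:=\max\{\tau^{dl}F_0,\ r_l\epsilon_j/\delta\}\le c_1r_l^{1/2} .
\]
Proposition~\ref{Prop_Decay} inductively produces $j$--approximations $(w_l,F_l)$ at scale $r_l$. Its hypotheses persist. Indeed, $|w_l-p|\lesssim\sum_mF_m\lesssim r_0^{1/2}$. Moreover, $\|\rd w_{l+1}\|_{C^1}\le\tau(\|\rd w_l\|_{C^1}+cF_l)$, which gives $\|\rd w_l\|_{C^1}\lesssim r_l^{1/2}$.

Fix $K\ge1$ and choose $l$ with $K\le r_lk_j<K/\tau$. Since $k_{j-1}=k_j^{1/j}$ and $d=N+3$,
\[
\tau^{dl}F_0\le(r_lk_{j-1})^d=O\big(k_j^{-d(1-1/j)}\big)=o\big(k_j^{-N-2}\big),\qquad\text{whereas}\qquad r_l\epsilon_j\ge k_j^{-N-2} .
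\]
So for all large $j$ there is a $j$--approximation $(w,F)$ at a scale $r$ with
\begin{equation}\label{Eq_Final}
K\le rk_j<K/\tau\qquad\text{and}\qquad F=r\epsilon_j/\delta,
\end{equation}
and $w\to p$ as $j\to\infty$.

\begin{step}
The constraint along the axis cannot hold.
\end{step}

Among the functions used to define $\Lambda$, choose $\ell$ with $a:=\rd_{x_0}\ell(v_1)\ne0$. The endomorphism $\mathsf s:=\sum_b\rd_{x_0}\ell(v_b)I_b$ of $T_pX$ is invertible. By Proposition~\ref{Prop_Neck} we can choose $\varphi$ such that
\[
e:=\mathsf s^{-1}\nabla\varphi(p)\qquad\text{satisfies}\qquad e^\perp\ne0 .
\]
Let $j\to\infty$ through indices with $(\ell_j,\varphi_j)=(\ell,\varphi)$, and apply Proposition~\ref{Prop_Linear} to the approximations \eqref{Eq_Final}. We have
\[
\varrho(w)/F=\varrho^j(w)/F-\delta\sin(k_j\ell)\nabla\varphi(w)+O(\epsilon_{j+1}/\epsilon_j).
\]
Along a subsequence, $rk_j\to K'\ge K$, and $k_j\ell\to\alpha+K'L$ modulo $2\pi$. Here $\alpha$ is a constant and $L$ is the linear function $\rd_{x_0}\ell$. Therefore
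\[
\sD V=-\varrho'+\delta\sin(\alpha+K'L)\nabla\varphi(p),\qquad\text{with }\|\varrho'\|_{C^d}\le1 .
\]
The map
\[
V_1:=V+\frac\delta{K'}\cos(\alpha+K'L)\,e
\]
solves $\sD V_1=-\varrho'$, and its $L^2$--norm is bounded independently of $K$. Hence so is $\|V_1\|_{C^2(Q_{1/4})}$. By Proposition~\ref{Prop_Constraint}, $\del_t^2V^\perp$ is also bounded on the axis independently of $K$.

Differentiate $(V_1-V)^\perp$ twice along the axis. It follows that
\[
\delta K'a^2|e^\perp|\,|\cos(\alpha+K'at)|\le c\qquad\text{for all }|t|<1/4,
\]
where $c$, $\delta$, $a$, and $e$ do not depend on $K$. This is false for large $K$. Hence $\nu=0$.
\end{proof}

\end{document}
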